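\documentclass[a4paper,12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\VV}{\mathcal V}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\EE}{\mathcal E}
\newcommand{\GG}{\mathcal G}
\newcommand{\TT}{\mathcal T}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Pa}{\overline{\mathbb P}}
\newcommand{\Ea}{\overline{\mathbb E}}
\newcommand{\tail}{\overline\Phi}
\newcommand{\one}{\mathbf 1}
\newcommand{\s}{\sigma}

\begin{document}

\title[Aging in Metropolis dynamics of perturbed spin glasses]{Aging in Metropolis dynamics of general spin glasses with a weak random energy term}
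\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{82C44, 60K35, 60G70}
\keywords{aging, Metropolis dynamics, spin glasses, Sherrington--Kirkpatrick model, clock process, arcsine law}

\begin{abstract}
Take any Hamiltonian on $\{-1,1\}^n$ whose local fields are bounded in mean square, and add a weak Random Energy Model (REM) term to it. We prove that Metropolis dynamics then ages: at every temperature and from every initial distribution, the two-time correlation function converges almost surely to the arcsine law, in an explicit range of time-scales. The Hamiltonian may be that of the Sherrington--Kirkpatrick, mixed $p$-spin or Edwards--Anderson model, and the added term may be too weak to change the free energy. Its dynamics need not mix, and the proof uses no spectral gap. Gayrard's theorem for the REM, in its full domain of parameters, is the case of the zero Hamiltonian. As a consequence, a Baire generic mixed $p$-spin model ages along a subsequence of volumes with no added term.
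\end{abstract}

\maketitle

\section{Introduction}

A glass relaxes more and more slowly as it gets older. Bouchaud's trap model \cite{Bou,BD} explains this by a heavy-tailed distribution of trapping times. It predicts that the probability of finding the system in the same state at two times is an arcsine distribution function of their ratio. The mathematical problem is to derive this prediction from a microscopic dynamics.

For the Random Hopping dynamics, which is a time change of the simple random walk, this was done for the REM in \cite{BBG,BC} and for the $p$-spin models in \cite{BBC,BG}. Arcsine aging in a logarithmically correlated potential was recently obtained in \cite{CLMS}. The trajectories of Metropolis dynamics, on the other hand, depend on the Hamiltonian. After work on asymmetric rates \cite{MM}, on a truncated REM \cite{G15} and on the clock process \cite{CW}, Gayrard \cite{G} proved that Metropolis dynamics of the REM ages, almost surely and in the optimal domain of parameters. She also suggested that the approach might extend to more general mean-field Hamiltonians. How far the trap picture survives correlations is debated in the physics literature as well \cite{BAB,SC}.

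The proofs in \cite{CW,G} need the dynamics to mix quickly once the time spent in deep traps is removed. This is not to be expected when the Hamiltonian contains a low temperature spin glass with interactions of low degree. Such a term has extensive barriers of its own \cite{BJ,KW}, and little is known about where it leads the dynamics in exponential time.

We show here that none of this information is needed. An arbitrarily weak REM term produces arcsine aging in the presence of any regular Hamiltonian, however strong and however correlated.

\subsection{Main result}

Let $\VV_n=\{-1,1\}^n$, and write $x\sim y$ when $x$ and $y$ differ in one coordinate. A \emph{background} is a sequence of functions $U_n:\VV_n\to\mathbb R$. We call it \emph{$L$-regular} if, for all large $n$,
\begin{equation}\label{L}
\sum_{y\sim x}\bigl(U_n(y)-U_n(x)\bigr)^2\le L^2n\qquad\text{for all }x\in\VV_n .
\end{equation}
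We set $D_n=\max_{x\sim y}|U_n(y)-U_n(x)|$, which is at most $L\sqrt n$ under \eqref{L}. For each $n$ let $(g_x)_{x\in\VV_n}$ be independent standard Gaussian variables. They are defined for all $n$ on one probability space, with law $\PP$. Given $v_n>0$, the Hamiltonian is
\begin{equation}\label{H}
H_n(x)=U_n(x)-\sqrt{v_n}\,g_x .
\end{equation}
Metropolis dynamics at inverse temperature $\beta>0$ is the Markov jump process $X_n$ with rates $n^{-1}e^{-\beta[H_n(y)-H_n(x)]^+}$, $x\sim y$. Its initial distribution $\mu_n$ is arbitrary but does not depend on $g$. We write $P_{\mu_n}$ for its law given $g$. On a time-scale $c_n$ we consider the same correlation function as in \cite{G},
\begin{equation}
\CC_n(t,s)=P_{\mu_n}\bigl(X_n(c_nt)=X_n(c_n(t+s))\bigr),\qquad t,s>0 .
\end{equation}

\begin{theorem}\label{main}
Let $U_n$ be any $L$-regular background, and let $\beta>0$ and $0<\alpha<1$. Suppose that
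\begin{equation}\label{scales}
\frac{v_n}{D_n+\log n}\to\infty,\qquad \frac{\log c_n}{\beta^2v_n}\to\alpha,
\end{equation}
and that
\begin{equation}\label{entropy}
\limsup_{n\to\infty}\frac{\alpha^2\beta^2v_n}{2n}<\log\bigl(1+e^{-\sqrt2\,\beta L}\bigr).
\end{equation}
Then for all $t,s>0$, $\PP$-almost surely,
\begin{equation}\label{asl}
\lim_{n\to\infty}\CC_n(t,s)=\frac{\sin\alpha\pi}{\pi}\int_0^{t/(t+s)}u^{\alpha-1}(1-u)^{-\alpha}\,du .
\end{equation}
\end{theorem}

\begin{remark}
Take $U_n=0$, $v_n=n$ and $\log c_n\sim n\beta\sqrt{2\varepsilon\log2}$. The hypotheses become $0<\varepsilon<1$ and $\beta>\sqrt{2\varepsilon\log 2}$, and we recover Theorem 1.1 of \cite{G}.
\end{remark}

\begin{remark}
If $v_n=o(n)$, then \eqref{entropy} holds automatically. By Jensen's inequality the REM term changes the expected logarithm of the partition function by at most $\beta^2v_n/2$, so it leaves the limiting free energy unchanged.
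\end{remark}

\begin{remark}
The traps that produce \eqref{asl} are created by the REM term. We do not prove aging for the Sherrington--Kirkpatrick model or a pure $p$-spin model without this term, and we do not claim that \eqref{entropy} is optimal when $L>0$.
\end{remark}

\subsection{Aging without mixing}

From here on we mostly drop the index $n$. Put
\[
\s=\beta\sqrt{v_n},\qquad \theta=\alpha^2/2,\qquad w(x)=e^{-\beta U(x)},\qquad \tau(x)=w(x)e^{\s g_x},
\]
and define weights and conductances by
\begin{equation}\label{mw}
m(x)=\min\{w(x),\tau(x)\},\qquad \omega(x,y)=n^{-1}\min\{\tau(x),\tau(y)\},\quad x\sim y .
\end{equation}
The rates of $X$ are $\omega(x,y)/\tau(x)$. The \emph{exploration process} $Y$ is the chain with rates $\omega(x,y)/m(x)$. For $U=0$ this is the chain introduced in \cite{CW}. Let $\ell_A(u)$ be the time spent by $Y$ in the set $A$ up to time $u$, and let $\ell_x=\ell_{\{x\}}$. The rescaled \emph{clock process} is
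\begin{equation}\label{clock}
S(u)=\sum_xZ_x\,\ell_x(u),\qquad Z_x=c_n^{-1}e^{\s g_x^+},
\end{equation}
and we realize $X$ through $X(c_nS(u))=Y(u)$.

About $e^{\theta\s^2}$ vertices must be visited before one with $Z_x\approx1$ is found. Our only requirement on $Y$ is that, over a somewhat longer time, it does not linger in any set of about that size.

\smallskip
\noindent\textbf{Condition (S).} There are $\eta>0$, a sequence $\Gamma=e^{o(\s^2)}$, and events $\Omega_n$ with $\PP(\Omega_n^c)=O(n^{-k})$ for every $k$, such that the following holds on $\Omega_n$, with $T=e^{(\theta+\eta)\s^2}$. For all $x,y\in\VV_n$ and all $A\subset\VV_n$ with $|A|\le T$,
\begin{equation}\label{S}
P_y\bigl(\ell_x(T)>\Gamma\bigr)\le e^{-n^2},\qquad
P_y\bigl(\ell_A(T)>e^{(\theta-\eta)\s^2}\bigr)\le e^{-n^2}.
\end{equation}

Let $V_\alpha$ be the subordinator with zero drift and L\'evy measure $\alpha z^{-1-\alpha}dz$.

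\begin{theorem}\label{criterion}
Let $U_n$ be any background for which \eqref{scales} and Condition (S) hold, with $0<\alpha<1$. Fix $0<t_1<\dots<t_k$. Then, $\PP$-almost surely, the law under $P_{\mu_n}$ of
\[
\bigl(\one\{X(c_nt_i)=X(c_nt_j)\}\bigr)_{i<j}
\]
converges to the law of $\bigl(\one\{\text{the range of $V_\alpha$ avoids }[t_i,t_j]\}\bigr)_{i<j}$.
\end{theorem}

\begin{proposition}\label{spread}
The hypotheses of Theorem \ref{main} imply Condition (S).
\end{proposition}

The usual route to such a theorem is to show that $S(a_n\,\cdot)$ converges to $V_\alpha$ for some scale $a_n$. This requires traps to be found at an asymptotically constant rate, which is what mixing provides. For a general background we have no control on this rate. However, the correlation function depends only on the \emph{range} of the clock, and the range is unchanged by a reparametrization. We therefore measure time by the accumulated probability of finding a trap, computed along the trajectory. In that time the clock converges whatever the trajectory does.

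Several ingredients come from earlier work. That the exploration process does not depend on the depths of the local minima is a key observation of \cite{G}; see also \cite{CW}. Traps are listed in their order of discovery in \cite{FM,MM}. The passage to almost sure statements by means of two independent trajectories goes back to \cite{BS}. Proposition \ref{spread} rests on a path argument in the tradition of \cite{DSC,FIKP}, except that our paths only have to disperse and need not join prescribed endpoints. It shares with \cite{LMRRW} the idea that a slowly mixing chain can still be controlled locally.

\subsection{Application to spin glasses}

By conditioning, Theorem \ref{main} applies to random backgrounds that are independent of $g$. The initial distribution may then depend on the background.

The \emph{mixed $p$-spin model} with coefficients $\gamma=(\gamma_p)_{p\ge2}\in\ell^2$ is the centered Gaussian field on $\VV_n$ with covariance $n\xi(x\cdot y/n)$, where $\xi(q)=\sum_p\gamma_p^2q^p$. The Sherrington--Kirkpatrick model has $\xi(q)=q^2/2$. The \emph{Edwards--Anderson model} on a graph with vertex set $\{1,\dots,n\}$ is $-\sum J_{ij}x_ix_j$, where the sum is over the edges and the $J_{ij}$ are independent standard Gaussian variables.

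\begin{corollary}\label{glasses}
Let $\beta>0$, $0<\alpha<1$ and $c_n=e^{\alpha\beta^2v_n}$. Suppose that either
\begin{enumerate}
\item $U_n$ is a mixed $p$-spin model with $\xi''(1)<\infty$, and $v_n/\sqrt n\to\infty$; or
\item $U_n$ is the Edwards--Anderson model on graphs of bounded degree, and $v_n/\log n\to\infty$.
\end{enumerate}
There is $\epsilon_0>0$, depending only on $\beta$ and on $\xi$ or the degree bound, such that \eqref{asl} holds almost surely whenever $v_n\le\epsilon_0n$.
\end{corollary}

Since interactions of high degree approximate the REM, we also obtain a statement with no added term.

\begin{corollary}\label{generic}
Fix a countable set $\Theta$ of parameters $(\beta,\alpha,t,s)$. For every $\gamma$ in a dense $G_\delta$ subset of $\ell^2$ there are $n_k\to\infty$ and $\bar v_k\ge n_k^{1-1/k}$ with the following property. For all parameters in $\Theta$, Metropolis dynamics of the mixed $p$-spin model $\gamma$, started from the uniform measure, satisfies \eqref{asl} in probability along $(n_k)$, on the time-scale $e^{\alpha\beta^2\bar v_k}$.
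\end{corollary}

Section \ref{S2} proves Proposition \ref{spread}. Section \ref{S3} reduces the clock to a sum of conditionally independent variables, and Section \ref{S4} proves that this sum converges. The theorems and corollaries are deduced in Section \ref{S5}.

\smallskip
\noindent\textbf{Conventions.} We always take $n$ large, and we write $\tail$ for the standard Gaussian tail. By \eqref{scales}, powers of $n$ are $e^{o(\s^2)}$, and we can fix a sequence $h=h_n$ with
\begin{equation}\label{h}
h=o(\s),\qquad h^2/\log n\to\infty,\qquad \beta D_n\le\s h .
\end{equation}

\section{Spreading of the exploration process}\label{S2}

In this section we assume the hypotheses of Theorem \ref{main}. By \eqref{entropy} we can choose $\kappa>\sqrt2\beta L$ and $\eta_0>0$ such that
\begin{equation}\label{kappa}
(\theta+\eta_0)\s^2\le(b-\eta_0)n,\qquad\text{where } b=\log(1+e^{-\kappa}).
\end{equation}
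Call $x$ a \emph{hill} if $g_x<-h$, and put $K=\lceil8n/h^2\rceil=o(n)$. Let $\Omega_n$ be the event that every vertex has fewer than $K$ hills among its neighbors and that $\min_xg_x\ge-n$. Since $ne^{-h^2/2}\le e^{-h^2/4}$,
\[
\PP(\Omega_n^c)\le2^n\bigl(ne^{-h^2/2}\bigr)^K+2^ne^{-n^2/2}\le e^{-n}.
\]

\subsection{A functional inequality for small sets}

Let $\|f\|^2=\sum_xm(x)f(x)^2$. The Dirichlet form of $Y$ is $\EE(f)=\sum\omega(x,y)(f(x)-f(y))^2$, where the sum is over the edges.

\begin{lemma}\label{FK}
Let $\chi=\kappa/(\kappa+b)<1$. There is a deterministic sequence $\Lambda=e^{o(\s^2)}$ such that on $\Omega_n$, for all $A\subset\VV_n$ and all $f:\VV_n\to\mathbb R$,
\begin{equation}\label{eqFK}
\sum_{x\in A}m(x)f(x)^2\le\Lambda|A|^\chi\,\EE(f)+\Lambda|A|\,e^{-(\theta+\eta_0)\s^2}\|f\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
We send a random path out of each vertex, and show that the entropy it gains exceeds the energy it climbs.

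\emph{The length of the paths.} The function $\psi(k)=\log\binom nk-\kappa k$ is concave, vanishes at $0$, and is maximal at some $k_0\le n/2$. Since $\sum_ke^{\psi(k)}=e^{bn}$, we have $\psi(k_0)\ge bn-\log(n+1)$. By concavity,
\begin{equation}\label{psi}
\psi(k)\ge bk,\qquad 0\le k\le k_0 .
\end{equation}
Let $k_*$ be the least $k$ with $\psi(k)\ge(\theta+\eta_0)\s^2$. Then $k_*\le k_0$ by \eqref{kappa}, and $k_*=O(\s^2)$ by \eqref{psi}.

\emph{Their entropy.} Given $x$, build a path $\pi_0=x,\pi_1,\dots,\pi_{k_*}$ as follows. At each step, flip a coordinate chosen uniformly among those that have not yet been flipped and do not lead to a hill. After $j$ steps there are at least $n-j-K$ choices. The vertex $\pi_k$ lies at distance $k$ from $x$, and it equals a given vertex with probability at most
\[
\frac{k!}{\prod_{j<k}(n-j-K)}\le\Bigl(1-\frac{2K}n\Bigr)^{-k}\binom nk^{-1}\le e^{o(\s^2)}\binom nk^{-1}.
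\]

\emph{Their energy.} By \eqref{L}, each increment of $\beta U(\pi_k)$ has conditional second moment at most $\beta^2L^2n/(n/2-K)\le\kappa^2$. Its conditional mean is thus at most $\kappa$. Kolmogorov's inequality for the martingale part shows that, with probability at least $3/4$,
\begin{equation}\label{climb}
\beta U(\pi_k)-\beta U(x)\le\kappa k+2\kappa\sqrt{k_*}\qquad\text{for all }k\le k_* .
\end{equation}
Let $Q_x$ be the law of the path conditioned on \eqref{climb}. Exactly $\binom nk$ vertices lie at distance $k$ from a given $y$, so
\begin{equation}\label{cong}
\sum_{x\in A}Q_x(\pi_k=y)\le e^{o(\s^2)}\min\Bigl\{1,\ |A|\binom nk^{-1}\Bigr\}.
\end{equation}
For $k\ge1$ the vertex $\pi_k$ is not a hill, and hence $m(\pi_k)\ge e^{-\s h}w(\pi_k)$. Using \eqref{climb} and \eqref{mw} we find that, $Q_x$-almost surely, for $1\le k\le k_*$,
\begin{equation}\label{weights}
m(x)\le e^{\kappa k+o(\s^2)}m(\pi_k),\qquad m(x)\le e^{\kappa k+o(\s^2)}\omega(\pi_{k-1},\pi_k).
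\end{equation}
The second bound also holds for $k=1$ when $x$ is a hill, because $\tau(x)\ge m(x)$.

\emph{Summation.} By the Cauchy--Schwarz inequality,
\[
f(x)^2\le2f(\pi_{k_*})^2+2k_*\sum_{k=1}^{k_*}\bigl(f(\pi_k)-f(\pi_{k-1})\bigr)^2 .
\]
Multiply by $m(x)$, take the expectation under $Q_x$, and sum over $x\in A$. By \eqref{weights} and \eqref{cong}, the left side of \eqref{eqFK} is at most
\[
e^{o(\s^2)}\Bigl(|A|e^{-\psi(k_*)}\|f\|^2+\max_{k\le k_*}\min\bigl\{e^{\kappa k},|A|e^{-\psi(k)}\bigr\}\,\EE(f)\Bigr).
\]
By \eqref{psi}, the minimum is at most $(e^{\kappa k})^{1-\chi}(|A|e^{-bk})^\chi=|A|^\chi$.
\end{proof}

\subsection{Proof of Proposition \ref{spread}}

Work on $\Omega_n$. Fix a nonempty set $A$ and put $\lambda=(\Lambda|A|^\chi)^{-1}$. The generator $\mathcal L$ of $Y$ is self-adjoint in $\ell^2(m)$. By Lemma \ref{FK}, the largest eigenvalue of $\mathcal L+\lambda\one_A$ is at most $\lambda\Lambda|A|e^{-(\theta+\eta_0)\s^2}$. The Feynman--Kac formula gives
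\[
E_y\,e^{\lambda\ell_A(T)}=\bigl(e^{T(\mathcal L+\lambda\one_A)}1\bigr)(y)\le\Bigl(\frac{m(\VV_n)}{m(y)}\Bigr)^{1/2}\exp\bigl(\lambda\Lambda|A|Te^{-(\theta+\eta_0)\s^2}\bigr).
\]
Moreover $\log(m(\VV_n)/m(y))\le n\log2+\beta nD_n+\s n=O(n^{3/2})$. By Markov's inequality,
\begin{equation}\label{occ}
P_y\Bigl(\ell_A(T)>\Lambda|A|Te^{-(\theta+\eta_0)\s^2}+2n^2\Lambda|A|^\chi\Bigr)\le e^{-n^2}.
\end{equation}
Choose $\eta>0$ with $3\eta<\eta_0$ and $\chi(\theta+\eta)<\theta-\eta$, and take $T=e^{(\theta+\eta)\s^2}$. When $|A|\le T$, the threshold in \eqref{occ} is at most $e^{(\theta-\eta)\s^2}$. When $|A|=1$, it is at most $\Gamma=3n^2\Lambda$. \qed

\section{The landscape along the trajectory}\label{S3}

From now on, and until the end of the proof of Theorem \ref{criterion}, we assume only \eqref{scales} and Condition (S). We write $\Pa$ and $\Ea$ for the joint law and expectation of $g$ and the trajectory. An event holds \emph{with overwhelming probability} if its complement has $\Pa$-probability $O(n^{-k})$ for every $k$.

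Condition (S) remains true if $\eta$ is decreased or $\Gamma$ is increased. We take $\eta<(\alpha-\theta)/2$ and fix $\rho>0$ with
\begin{equation}\label{rho}
2\rho<(\alpha-\theta)/2,\qquad 2\rho^2<\alpha\eta/2 .
\end{equation}
Put
\[
a=\frac{\log c_n}\s,\qquad\alpha_n=\frac a\s,\qquad r=\rho\s,\qquad M=\Bigl\lceil\frac n{\tail(a+4h)}\Bigr\rceil .
\]
Then $\alpha_n\to\alpha$, and both $M$ and $e^{a^2/2}$ are of the form $e^{(\theta+o(1))\s^2}$. We may therefore take $\Gamma=e^{o(\s^2)}$ so large that
\begin{equation}\label{Gamma}
\Gamma^{-\alpha_n}\,nMe^{-a^2/2}\le e^{-h^2}.
\end{equation}
The first bound in \eqref{S} forces $T\le2^n\Gamma$. Hence $\s^2=O(n)$ and $nM<2^n$. We will repeatedly use the subadditivity of $z\mapsto z^{\alpha_n}$ together with
\begin{equation}\label{moment}
\E Z_x^{\alpha_n}\le2e^{-a^2/2},\qquad \E\bigl[Z_x^{\alpha_n}\mid g_x>2r\bigr]\le e^{(-\theta+2\rho^2+o(1))\s^2}.
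\end{equation}

Let $x_1,x_2,\dots$ be the distinct vertices visited, in order of first visit. Let $\zeta$ be the time at which $Y$ reaches $x_{M+1}$.

\subsection{Sequential exposure}

The process $X$ can be built by proposing a uniform neighbor $y$ of the current state $x$ at rate one, and accepting it with probability $\min\{1,\tau(y)/\tau(x)\}$. Let $z_1=X(0)$, and let $z_2,z_3,\dots$ be the other vertices in the order in which they are first proposed. Each of $x_1,\dots,x_M$ is among $z_1,\dots,z_{nM}$.

\begin{lemma}\label{expose}
Under $\Pa$ the variables $g_{z_i}$ are independent standard Gaussians. For every function $F\ge0$, every $N\le2^n$ and every $u\in\mathbb R$,
\begin{equation}\label{pairs}
\Ea\sum_{i\le N}F(g_{z_i})\one\{g_y>u\text{ for some }y\sim z_i\}\le2nN\,\tail(u)\,\E F(g_x).
\end{equation}
\end{lemma}

\begin{proof}
Until $z_i$ is first proposed, the construction has read $g$ only at $z_1,\dots,z_{i-1}$. Given this history, all other values are therefore independent standard Gaussians. This proves the first claim. It also shows that pairs $(z_i,y)$ with $y\notin\{z_1,\dots,z_i\}$ contribute at most $nN\tail(u)\E F(g_x)$ to \eqref{pairs}. The remaining pairs contribute at most
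\[
\Ea\sum_{j\le N}\one\{g_{z_j}>u\}\sum_{x\sim z_j,\ x\notin\{z_1,\dots,z_j\}}F(g_x),
\]
which obeys the same bound.
\end{proof}

\begin{lemma}\label{horizon}
With overwhelming probability, $S(\zeta)\ge n$.
\end{lemma}

\begin{proof}
With probability at least $1-e^{-n}$, one of $z_1,\dots,z_M$ has $g>a+4h$. Let $z$ be the first. By \eqref{pairs}, the probability that $z$ has a neighbor with $g>h$ is at most $4n^2\tail(h)$. If it has none, then \eqref{h} gives $\tau(z)/\tau(y)\ge c_ne^{2\s h}$ for all $y\sim z$. In that case $z$ is accepted when first proposed, so it is among $x_1,\dots,x_M$. Given $g$, the first holding time of $X$ at $z$ is exponential with mean at least $c_ne^{2\s h}$. It is smaller than $nc_n$ with probability at most $ne^{-2\s h}$.
\end{proof}

\subsection{Blocks}

Split $x_1,\dots,x_M$ into consecutive \emph{blocks} of $B=\lceil Me^{-\eta\s^2/2}\rceil$ vertices, the last one possibly shorter. There are $J\le2e^{\eta\s^2/2}$ blocks. Let $u_{j-1}$ be the time at which $Y$ first enters block $j$, and let $u_J=\zeta$. For $x$ in block $j$, put
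\[
l_x=\ell_x(u_j),\qquad l_x^{\rm late}=\ell_x(\zeta)-l_x .
\]

\begin{lemma}\label{local}
Let $Y'$ be an independent copy of $Y$ in the same environment, with corresponding $\ell'$ and $\zeta'$. With overwhelming probability:
\begin{enumerate}
\item[(i)] $\zeta\le T$ and $\max_x\ell_x(\zeta)\le\Gamma$;
\item[(ii)] $\sum_{i\le M}l^{\rm late}_{x_i}\le2e^{(\theta-\eta/2)\s^2}$;
\item[(iii)] $\ell'_{\{x_1,\dots,x_M\}}(\zeta')\le e^{(\theta-\eta)\s^2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the first bound in \eqref{S} and a union bound, all local times at time $T$ are at most $\Gamma$. Since $M\Gamma<T$, more than $M$ vertices have been visited by then. This gives (i). For (ii), apply the strong Markov property at each $u_j$ and the second bound in \eqref{S}, with $A$ equal to block $j$. Then sum over the $J=e^{O(n)}$ blocks. For (iii), apply the same bound to $Y'$ conditionally on $Y$, and use (i) for $Y'$.
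\end{proof}

\subsection{Traps}

Define
\[
\DD=\{x:\ g_x>2r,\text{ and }g_y\le r\text{ for all }y\sim x\},
\]
and let $\GG$ be the $\sigma$-algebra generated by $\DD$ and $(g_y)_{y\notin\DD}$. The set $\DD$ does not change when the values $g_x$, $x\in\DD$, vary in $(2r,\infty)$. If $x\in\DD$ and $y\sim x$, then $m(x)=w(x)$ and, since $\s r>\beta D_n$, also $\omega(x,y)=\tau(y)/n$. The rates of $Y$ are thus $\GG$-measurable. We conclude:
\begin{equation}\label{indep}
\begin{gathered}
\text{given $\GG$ and $Y$, the variables $(g_x)_{x\in\DD}$ are independent}\\
\text{standard Gaussians conditioned to exceed $2r$.}
\end{gathered}
\end{equation}
The same is true given $\GG$, $Y$ and $Y'$.

The set of \emph{traps} is
\[
\TT=\{x\in\DD\cap\{x_1,\dots,x_M\}:\ \Gamma^{-1}\le l_x\le\Gamma\}.
\]
It is determined by $\GG$ and $Y$. For $x\in\TT$ put $W_x=l_xZ_x$, and let $\Sigma_x$ be the sum of $W_y$ over the other traps $y$ in the block of $x$. The rest of the clock is
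\[
\Delta=S(\zeta)-\sum_{x\in\TT}W_x\ \ge0 .
\]

\begin{lemma}\label{rest}
Let $\delta=n^{-3}$. With overwhelming probability, $\Delta\le\delta$. Moreover $\Pa(\Sigma_x>\delta\mid\GG,Y)\le\delta$ for every $x\in\TT$.
\end{lemma}

\begin{proof}
Restrict to the event, depending only on $Y$, on which (i) and (ii) of Lemma \ref{local} hold. Then $\Delta\le\Delta_1+\Delta_2+\Delta_3+\Delta_4$, with the following four terms.

The term $\Delta_1$ comes from vertices with $g_x\le2r$. It is at most
\[
Te^{2\s r}/c_n=e^{(\theta+\eta+2\rho-\alpha+o(1))\s^2}.
\]

The term $\Delta_2$ comes from the other vertices outside $\DD$. Each of them has a neighbor with $g>r$ and has local time at most $\Gamma$. By \eqref{pairs} with $N=nM$, and \eqref{moment},
\[
\Ea\Delta_2^{\alpha_n}\le4n^2M\,\Gamma^{\alpha_n}\tail(r)e^{-a^2/2}=e^{(-\rho^2/2+o(1))\s^2}.
\]

The term $\Delta_3$ is the sum of $l_xZ_x$ over those $x\in\{x_1,\dots,x_M\}$ with $l_x<\Gamma^{-1}$. By Lemma \ref{expose}, \eqref{moment} and \eqref{Gamma}, $\Ea\Delta_3^{\alpha_n}\le2e^{-h^2}$.

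The term $\Delta_4$ is the sum of $l_x^{\rm late}Z_x$ over $x\in\DD\cap\{x_1,\dots,x_M\}$. By \eqref{indep}, \eqref{moment} and H\"older's inequality,
\begin{align*}
\Ea\bigl[\Delta_4^{\alpha_n}\mid\GG,Y\bigr]&\le M^{1-\alpha_n}\bigl(2e^{(\theta-\eta/2)\s^2}\bigr)^{\alpha_n}e^{(-\theta+2\rho^2+o(1))\s^2}\\
&=e^{(-\alpha\eta/2+2\rho^2+o(1))\s^2}.
\end{align*}

By \eqref{h}, \eqref{rho} and the choice of $\eta$, all four bounds decay faster than any power of $n$. Markov's inequality gives the first claim. The second follows in the same way from
\[
\Ea\bigl[\Sigma_x^{\alpha_n}\mid\GG,Y\bigr]\le B\,\Gamma^{\alpha_n}e^{(-\theta+2\rho^2+o(1))\s^2}\le e^{(-\min\{\eta/2,\,\theta\}+2\rho^2+o(1))\s^2},
\]
since \eqref{rho} implies $2\rho^2<\min\{\eta/2,\theta\}$.
\end{proof}

\section{Convergence of the reparametrized clock}\label{S4}

For $l\in[\Gamma^{-1},\Gamma]$, let $W^{(l)}$ have the law of $lZ_x$ given $g_x>2r$, and let $p(l)=\PP(W^{(l)}>1)$.

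\begin{lemma}\label{tails}
The following hold uniformly in $l\in[\Gamma^{-1},\Gamma]$.
\begin{enumerate}
\item[(i)] $p(l)=e^{(-\theta+2\rho^2+o(1))\s^2}$. In particular $p(l)\to0$.
\item[(ii)] Uniformly over measurable $F$ with $|F(z)|\le\min\{z,1\}$,
\[
\E F(W^{(l)})=p(l)\Bigl(\int_0^\infty F(z)\,\alpha z^{-1-\alpha}dz+o(1)\Bigr).
\]
\item[(iii)] For each $\epsilon>0$, the density of $\log W^{(l)}$ on $[\log\epsilon,\infty)$ is at most $C_\epsilon\,p(l)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\log W^{(l)}=\s(g_x-a_l)$, where $a_l=a-\s^{-1}\log l=(\alpha+o(1))\s$. Since $2\rho<\alpha$, it follows that $p(l)=\tail(a_l)/\tail(2r)$, which gives (i). By the asymptotics of the Mills ratio, the density of $\log W^{(l)}$ at $u$ equals
\[
p(l)\,(\alpha+o(1))\exp\Bigl(-\frac{a_l}\s u-\frac{u^2}{2\s^2}\Bigr)\one\{u>\s(2r-a_l)\},
\]
where the $o(1)$ does not depend on $u$. This gives (iii). As $0<\alpha<1$, it gives (ii) by dominated convergence.
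\end{proof}

List the traps as $y_1,\dots,y_Q$ in order of first visit, and put $W_i=W_{y_i}$ and $p_i=p(l_{y_i})$. For $i>Q$, let the $W_i$ be independent copies of $W^{(1)}$, and put $p_i=p(1)$. These auxiliary variables are counted as part of the trajectory, so $P_{\mu_n}$ averages over them. Define
\[
A_i=p_1+\dots+p_i,\qquad R_i=W_1+\dots+W_i,\qquad \mathcal R_n(u)=\sum_{i:\,A_i\le u}W_i .
\]
The sequence $(A_i)$ is determined by $\GG$ and $Y$. It is the new time parameter.

\begin{proposition}\label{conv}
$\PP$-almost surely, the law of $\mathcal R_n$ under $P_{\mu_n}$ converges to that of $V_\alpha$ in the Skorokhod $J_1$ topology.
\end{proposition}

\begin{proof}
Let $\phi(u,z)$ be a continuous function on $[0,\infty)\times(0,\infty)$ that vanishes for large $u$ and satisfies $0\le\phi(u,z)\le C\min\{z,1\}$. Put
\[
G=\exp\Bigl(-\sum_i\phi(A_i,W_i)\Bigr),\qquad \Psi(u)=\int_0^\infty\bigl(1-e^{-\phi(u,z)}\bigr)\alpha z^{-1-\alpha}dz .
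\]
We claim that, $\PP$-almost surely,
\begin{equation}\label{laplace}
E_{\mu_n}G\to\exp\Bigl(-\int_0^\infty\Psi(u)\,du\Bigr).
\end{equation}

\emph{The conditional mean.} By \eqref{indep} and Lemma \ref{tails}(ii),
\[
\Ea[G\mid\GG,Y]=\prod_i\bigl(1-p_i(\Psi(A_i)+o(1))\bigr),
\]
where the product runs over the indices for which $A_i$ lies in a fixed bounded interval. The sum $\sum_ip_i\Psi(A_i)$ is a Riemann sum whose mesh tends to zero by Lemma \ref{tails}(i). The product thus converges to the right side of \eqref{laplace}, uniformly in $\GG$ and $Y$. The same is then true of $\E[E_{\mu_n}G\mid\GG]$.

\emph{The conditional variance.} Let $G'$ and $\TT'$ be defined from $Y'$. Given $\GG$, the paths $Y$, $Y'$ and the family $(g_x)_{x\in\DD}$ are independent. Hence
\[
\E\operatorname{Var}(E_{\mu_n}G\mid\GG)=\Ea\operatorname{Cov}(G,G'\mid\GG,Y,Y').
\]
Both $G$ and $G'$ are products of factors in $[0,1]$, one for each trap or auxiliary variable. Only the two factors $G_x,G_x'$ that belong to a common trap $x$ are conditionally dependent. Their covariance is at most the conditional mean of $1-G_x$ in absolute value, and this mean is $O(p(l_x))$. Therefore
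\[
\bigl|\operatorname{Cov}(G,G'\mid\GG,Y,Y')\bigr|\le|\TT\cap\TT'|\,e^{(-\theta+2\rho^2+o(1))\s^2}.
\]
The path $Y'$ spends time at least $\Gamma^{-1}$ at each vertex of $\TT'$. By Lemma \ref{local}(iii), we thus have $|\TT\cap\TT'|\le\Gamma e^{(\theta-\eta)\s^2}$ with overwhelming probability. Since $2\rho^2<\eta$, the expected conditional variance is summable in $n$. This proves \eqref{laplace}.

Now apply \eqref{laplace} to a countable convergence determining family of functions $\phi$. Almost surely, under $P_{\mu_n}$, the point process $\sum_i\delta_{(A_i,W_i)}$ converges on $[0,\infty)\times(0,\infty]$ to the Poisson process with intensity $du\,\alpha z^{-1-\alpha}dz$. Next, for $k\in\mathbb N$ and rational $\epsilon>0$, take $\phi$ with
\[
z\one\{u\le k,\ z\le\epsilon\}\le\phi(u,z)\le z\one\{u\le k+1,\ z\le2\epsilon\}.
\]
Then $\int\Psi=O(k\epsilon^{1-\alpha})$. So $\sum_{A_i\le k}W_i\one\{W_i\le\epsilon\}$ tends to zero in $P_{\mu_n}$-probability as $n\to\infty$ and then $\epsilon\to0$. Convergence of the point process and negligibility of the small jumps imply $J_1$ convergence of the partial sums; see \cite[Section 7.2]{Res}.
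\end{proof}

\section{Proofs of the main results}\label{S5}

For $t>0$ let $I(t)=\min\{i:R_i>t\}$. Almost surely $V_\alpha$ passes a given level $t$ by a jump that starts strictly below $t$ and ends strictly above it \cite[Chapter III]{Ber}. Proposition \ref{conv} therefore implies that, $\PP$-almost surely and jointly for finitely many $t$,
\begin{equation}\label{passage}
\bigl(A_{I(t)},\,R_{I(t)-1},\,R_{I(t)}\bigr)
\end{equation}
converges in law to the time and the two endpoints of that jump.

It remains to locate $X$ at a \emph{fixed} time. While it is held by a trap, the process may make many short excursions. We use the randomness of the depth of the trap to show that a given time is unlikely to fall in one of them.

\begin{lemma}\label{locate}
For each $t>0$, $\PP$-almost surely,
\[
P_{\mu_n}\bigl(I(t)\le Q\text{ and }X(c_nt)=y_{I(t)}\bigr)\to1 .
\]
\end{lemma}

\begin{proof}
Fix a rational $\epsilon\in(0,t)$ and consider the disjoint events
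\[
\mathcal B_i=\{A_i\le1/\epsilon,\ R_{i-1}\le t-\epsilon,\ R_i\ge t+\epsilon\}.
\]
On $\mathcal B_i$ we have $I(t)=i$ and $W_i\ge2\epsilon$. By the convergence of \eqref{passage}, almost surely $\liminf_nP_{\mu_n}(\bigcup_i\mathcal B_i)$ tends to one as $\epsilon\to0$. By Lemmas \ref{horizon} and \ref{rest}, with overwhelming probability $\Delta\le\delta=n^{-3}$ and $R_Q\ge n-\delta$, so that $I(t)\le Q$. We will show that, for $i\le Q$,
\begin{equation}\label{goal}
\Pa\bigl(\mathcal B_i,\ \Delta\le\delta,\ X(c_nt)\ne y_i\mid\GG,Y\bigr)\le C_\epsilon\,\delta\,p_i .
\end{equation}
The sum of \eqref{goal} over the indices with $A_i\le1/\epsilon$ is $O(n^{-3})$. This is summable in $n$, so the lemma follows.

Let $x=y_i$, and let $j$ be its block. The variables $\Sigma_x$ and $W_i$ are conditionally independent. By Lemmas \ref{rest} and \ref{tails}, the event $\mathcal B_i\cap\{\Sigma_x>\delta\}$ has conditional probability at most $C_\epsilon\delta p_i$. It is thus enough to work on
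\[
\mathcal F=\{R_{i-1}\le t-\epsilon,\ \ \Sigma_x\le\delta,\ \ \Delta-l_x^{\rm late}Z_x\le\delta\}.
\]
Let $S^\circ(u)=S(u)-Z_x\ell_x(u)$ be the clock with $x$ removed. Given $\GG$ and $Y$, neither $\mathcal F$ nor $S^\circ$ depends on $g_x$. On $\mathcal F$,
\begin{equation}\label{Scirc}
R_{i-1}-\delta\le S^\circ(u_{j-1})\le S^\circ(u_j)\le R_{i-1}+2\delta\le t-\epsilon/2 .
\end{equation}
On $\mathcal B_i\cap\mathcal F$ we have $S(u_{j-1})=S^\circ(u_{j-1})<t<R_i\le S(u_j)$. The solution $u_*$ of $S(u_*)=t$ thus lies in $(u_{j-1},u_j)$. By \eqref{Scirc} it satisfies $\ell_x(u_*)>0$, and
\[
\log Z_x=\varphi(u_*),\qquad\text{where }\ \varphi(u)=\log\bigl(t-S^\circ(u)\bigr)-\log\ell_x(u).
\]
If $X(c_nt)=Y(u_*)$ differs from $x$, then $u_*$ belongs to
\[
\mathcal U=\{u\in(u_{j-1},u_j):\ \ell_x(u)>0,\ Y(u)\ne x\}.
\]
This set is a finite union of intervals, on each of which $\ell_x$ is constant. By \eqref{Scirc}, the Lebesgue measure of $\varphi(\mathcal U)$ is at most
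\[
\int_{u_{j-1}}^{u_j}\frac{dS^\circ(u)}{t-S^\circ(u)}\le\frac{6\delta}\epsilon .
\]
The set $\varphi(\mathcal U)$ does not depend on $g_x$. By Lemma \ref{tails}(iii), the conditional probability that $\mathcal F$ holds, $W_i\ge2\epsilon$ and $\log Z_x\in\varphi(\mathcal U)$ is at most $C_\epsilon\delta p_i$. This proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
The traps are distinct vertices. By Lemma \ref{locate}, up to events of vanishing probability, for $i<j$,
\[
\{X(c_nt_i)=X(c_nt_j)\}=\{I(t_i)=I(t_j)\}=\{R_{I(t_i)}>t_j\}.
\]
The result follows from the joint convergence of \eqref{passage}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{spread} and Theorem \ref{criterion}, $\CC_n(t,s)$ converges almost surely to the probability that the range of $V_\alpha$ avoids $[t,t+s]$. The last point of this range below $t+s$, divided by $t+s$, has the Beta$(\alpha,1-\alpha)$ distribution \cite[Chapter III]{Ber}. This gives \eqref{asl}.
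\end{proof}

\begin{proof}[Proof of Corollary \ref{glasses}]
In case (1), fix $x$. The Gaussian vector $(U_n(y)-U_n(x))_{y\sim x}$ has variances
\[
2n\bigl(\xi(1)-\xi(1-\tfrac2n)\bigr)\le4\xi'(1)
\]
and covariances
\[
n\bigl(\xi(1)-2\xi(1-\tfrac2n)+\xi(1-\tfrac4n)\bigr)\in\bigl[0,\tfrac4n\xi''(1)\bigr].
\]
Its covariance matrix thus has norm at most $4(\xi'(1)+\xi''(1))$. A chi-square variable with $n$ degrees of freedom exceeds $6n$ with probability at most $e^{-3n/2}$. By a union bound over $x$ and the Borel--Cantelli lemma, $U_n$ is almost surely $L$-regular with $L^2=24(\xi'(1)+\xi''(1))$. In particular $D_n=O(\sqrt n)$.

In case (2), let $d$ bound the degrees. The left side of \eqref{L} is at most $8d\sum J_{ij}^2$, which is at most $8d^2n$ for all large $n$, almost surely. Also $D_n=O(\sqrt{\log n})$ almost surely.

In both cases, apply Theorem \ref{main} conditionally on the background, with $\epsilon_0=\beta^{-2}\log(1+e^{-\sqrt2\beta L})$.
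\end{proof}

\begin{proof}[Proof of Corollary \ref{generic}]
Enumerate $\Theta$. Let $\mathcal O_k$ be the set of $\gamma\in\ell^2$ for which there are $n\ge k$ and $\bar v\ge n^{1-1/k}$ with the following property: for each of the first $k$ elements of $\Theta$, on the time-scale $e^{\alpha\beta^2\bar v}$, the $L^1$ distance between $\CC_n(t,s)$ and the right side of \eqref{asl} is less than $1/k$.

For fixed $n$ and $\bar v$, this distance is a continuous function of the covariance matrix of the Hamiltonian, and hence of $\gamma$. So $\mathcal O_k$ is open.

To see that it is dense, take a finitely supported $\gamma$ and a small $\epsilon>0$. By Corollary \ref{glasses}, the model $\gamma$ with an added REM term of variance $\bar v=\epsilon^2n$ has the required property for all large $n$. Fix such an $n$. Now replace the REM term by the coefficients $\gamma_p=\gamma_{p+1}=\epsilon/\sqrt2$, with $p$ beyond the support of $\gamma$. They add $n\epsilon^2q^p(1+q)/2$ to the covariance, where $q=x\cdot y/n$, and this tends to $n\epsilon^2\one\{x=y\}$ as $p\to\infty$. For large $p$ we obtain an element of $\mathcal O_k$ at distance $\epsilon$ from $\gamma$.

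By Baire's theorem, $\bigcap_k\mathcal O_k$ is a dense $G_\delta$ set.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BAB} M. Baity-Jesi, A. Achard-de Lustrac and G. Biroli. Activated dynamics: an intermediate model between REM and $p$-spin. arXiv:1805.04581.

\bibitem{BBC} G. Ben Arous, A. Bovier and J. \v Cern\'y. Universality of the REM for dynamics of mean-field spin glasses. \emph{Comm. Math. Phys.} 282 (2008).

\bibitem{BBG} G. Ben Arous, A. Bovier and V. Gayrard. Glauber dynamics of the random energy model, I and II. \emph{Comm. Math. Phys.} 235 and 236 (2003).

\bibitem{BC} G. Ben Arous and J. \v Cern\'y. The arcsine law as a universal aging scheme for trap models. \emph{Comm. Pure Appl. Math.} 61 (2008).

\bibitem{BJ} G. Ben Arous and A. Jagannath. Spectral gap estimates in mean field spin glasses. \emph{Comm. Math. Phys.} 361 (2018).

\bibitem{Ber} J. Bertoin. \emph{L\'evy Processes}. Cambridge University Press, 1996.

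\bibitem{BS} E. Bolthausen and A.-S. Sznitman. On the static and dynamic points of view for certain random walks in random environment. \emph{Methods Appl. Anal.} 9 (2002).

\bibitem{Bou} J.-P. Bouchaud. Weak ergodicity breaking and aging in disordered systems. \emph{J. Phys. I France} 2 (1992).

\bibitem{BD} J.-P. Bouchaud and D. S. Dean. Aging on Parisi's tree. \emph{J. Phys. I France} 5 (1995).

\bibitem{BG} A. Bovier and V. Gayrard. Convergence of clock processes in random environments and ageing in the $p$-spin SK model. \emph{Ann. Probab.} 41 (2013).

\bibitem{CW} J. \v Cern\'y and T. Wassmer. Aging of the Metropolis dynamics on the random energy model. \emph{Probab. Theory Related Fields} 167 (2017).

\bibitem{CLMS} A. Cortines, O. Louidor, H. Ma and A. \v Svejda. Aging in a spin glass with logarithmic correlations. arXiv:2608.13361.

\bibitem{DSC} P. Diaconis and L. Saloff-Coste. Nash inequalities for finite Markov chains. \emph{J. Theoret. Probab.} 9 (1996).

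\bibitem{FIKP} L. R. G. Fontes, M. Isopi, Y. Kohayakawa and P. Picco. The spectral gap of the REM under Metropolis dynamics. \emph{Ann. Appl. Probab.} 8 (1998).

\bibitem{FM} L. R. G. Fontes and P. Mathieu. On the dynamics of trap models in $\mathbb Z^d$. \emph{Proc. London Math. Soc.} 108 (2014).

\bibitem{G15} V. Gayrard. Convergence of clock processes and aging in Metropolis dynamics of a truncated REM. \emph{Ann. Henri Poincar\'e} 17 (2016). arXiv:1402.0388.

\bibitem{G} V. Gayrard. Aging in Metropolis dynamics of the REM: a proof. \emph{Probab. Theory Related Fields} 174 (2019). arXiv:1602.06081.

\bibitem{KW} A. Kouraich and S. Warzel. Lower bound on the mixing time of $p$-spin glasses. arXiv:2605.14681.

\bibitem{LMRRW} K. Liu, S. Mohanty, P. Raghavendra, A. Rajaraman and D. X. Wu. Locally stationary distributions: a framework for analyzing slow-mixing Markov chains. arXiv:2405.20849.

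\bibitem{MM} P. Mathieu and J.-C. Mourrat. Aging of asymmetric dynamics on the random energy model. \emph{Probab. Theory Related Fields} 161 (2015).

\bibitem{Res} S. I. Resnick. \emph{Heavy-Tail Phenomena}. Springer, 2007.

\bibitem{SC} D. A. Stariolo and L. F. Cugliandolo. Barriers, trapping times and overlaps between local minima in the dynamics of the disordered Ising $p$-spin model. arXiv:2004.09410.

\end{thebibliography}

\end{document}
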